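\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,slashed,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\mm}{\mathfrak m}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Ent}{\mathrm{Ent}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\cR}{\mathcal R}
\newcommand{\cB}{\mathcal B}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\be}{\mathbf e}
\newcommand{\wTCD}{\mathsf{wTCD}}
\newcommand{\TMCP}{\mathsf{TMCP}}
\newcommand{\sn}{\slashed{\nabla}}
\newcommand{\chib}{\underline{\chi}}
\newcommand{\etab}{\underline{\eta}}
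\newcommand{\omb}{\underline{\omega}}
\newcommand{\alb}{\underline{\alpha}}
\newcommand{\ab}{\underline{a}}
\newcommand{\fb}{\underline{f}}
\newcommand{\Nb}{\underline{N}}
\newcommand{\Vb}{\underline{V}}
\newcommand{\pib}{\underline{\pi}}

\begin{document}

\title{Optimal transport and strong cosmic censorship}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The optimal transport formulation of the Einstein equations makes sense on spaces which carry no metric tensor and need not be manifolds. We ask whether such spaces can continue a smooth space-time beyond its singularities. We prove that any continuation with a synthetic lower bound on the time-like Ricci curvature, even an infinite dimensional one, forces a family of incomplete geodesics of positive volume to have finite tidal energy: all their Jacobi fields have square integrable derivative. The exponent $2$ is sharp. We deduce strong cosmic censorship, in this synthetic formulation, for the spherically symmetric Einstein--Maxwell--scalar field system with large two-ended data, and for vacuum $T^3$-Gowdy and Bianchi IX space-times. Without symmetry, we show that Luk's vacuum weak null singularities and the stable scalar field big bangs have no synthetic extension. The black holes and the weak null singularities in this list do extend with a continuous metric.
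\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Optimal transport is now a standard way of handling Ricci curvature when no smooth structure is available. In Lorentzian signature, McCann \cite{McC} and Mondino--Suhr \cite{MS} showed that lower bounds on the time-like Ricci curvature amount to convexity of the Boltzmann--Shannon entropy along optimal transports. By adding a matching concavity property, \cite{MS} characterized the Einstein equations
\[
\Ric-\tfrac12\,\mathrm{Scal}\,g+\Lambda g=8\pi T.
\]
Combined with the theory of Cavalletti--Mondino \cite{CM}, this led to a notion of vacuum solution on measured Lorentzian pre-length spaces \cite[Appendix B]{MS}. One of the motivations given in \cite{MS} was to reach the singularities expected inside black holes.

The central question about these singularities is Penrose's \emph{strong cosmic censorship conjecture}. It asserts that the maximal globally hyperbolic development of generic initial data cannot be extended, so that general relativity is deterministic. Its content depends on which extensions are allowed. For continuous metrics it fails inside charged black holes \cite{D1,DR}, and the same mechanism is present inside rotating ones \cite{DL}. Christodoulou \cite{Chr} argued that one should exclude the extensions on which the field equations can hold in a weak sense.

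Optimal transport provides a very permissive weak sense. A synthetic solution may change dimension or topology, its curvature may be unbounded, and it has no charts in which one could compare Christoffel symbols. One might therefore expect it to pass through the mild singularities inside black holes, where the metric stays continuous and volumes stay positive. We prove that it cannot, and that the synthetic formulation of the conjecture holds in several of the main models where the classical one is known.

\subsection{Statement of the main results}

Let $(M,g)$ be a smooth space-time. A \emph{future synthetic extension} of $M$ is obtained by gluing to $M$, along an open set $O$, a measured Lorentzian geodesic space $X$ which reaches beyond $M$ to the future. On $O$ the time separation and the measure of $X$ are those of $g$. We ask that $X$ be globally hyperbolic and regular, and that it satisfy one of the two weakest synthetic Ricci lower bounds of \cite{CM}, for some $K\in\R$:
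\begin{itemize}
\item the entropy convexity condition $\wTCD^e_p(K,\infty)$, or
\item the measure contraction property $\TMCP^e(K,N)$, for some $N<\infty$.
\end{itemize}
See Definition \ref{def:ext}. One should think of $X$ as a small neighbourhood of a boundary point; the union $M\cup X$ need not be globally hyperbolic. Past extensions are defined by reversing time. The synthetic vacuum Einstein equations of \cite{MS} include the first condition, whatever the cosmological constant and the dimension bound.

The first theorem turns the existence of such a space into a property of the smooth geometry of $M$ alone. We measure vectors along a geodesic in a parallel frame.

\begin{theorem}[Theorem \ref{thm:main}]\label{thm:A}
Let $(M,g)$ be a smooth space-time with time-like Ricci curvature bounded below. If $M$ has a future synthetic extension, then from every point of some set of positive volume there issues a future inextendible time-like geodesic $\gamma:[0,T)\to M$, with $T<\infty$, which has \emph{finite tidal energy}:
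\begin{equation}\label{eq:tidal}
\int_0^T|\nabla_tJ|^2\,dt<\infty\quad\text{for every Jacobi field $J$ along $\gamma$.}
\end{equation}
Moreover, these geodesics sweep out $M$ with bounded density.
\end{theorem}

Our main application is to the censorship conjecture.

\begin{theorem}[Synthetic strong cosmic censorship; Theorems \ref{thm:LO}, \ref{thm:Gowdy}, \ref{thm:IX}]\label{thm:B}\leavevmode
\begin{enumerate}
\item Consider smooth, spherically symmetric, admissible two-ended asymptotically flat data of arbitrary size for the Einstein--Maxwell--scalar field system. For data in the open and dense class of Luk--Oh \cite{LO1,LO2}, the maximal development has no future synthetic extension.
\item For $T^3$-Gowdy vacuum data in the open and dense class of Ringstr\"om \cite{R3}, the maximal development has no future and no past synthetic extension.
\item A vacuum Bianchi IX space-time has a synthetic extension if and only if it is of Taub--NUT type.
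\end{enumerate}
\end{theorem}

No symmetry is ever imposed on the extension. In the next result the space-time has none either.

\begin{theorem}[Theorems \ref{thm:WNS}, \ref{thm:bang}]\label{thm:C}\leavevmode
\begin{enumerate}
\item The vacuum space-times with weak null singularities of Luk \cite[Theorem 4]{Luk} have no future synthetic extension.
\item The stable big bang solutions of \cite{RS,FRS} with non-trivial background scalar field have no past synthetic extension.
\end{enumerate}
\end{theorem}

\begin{remark}[A thermodynamic interpretation]
Send a cloud of dust from $M$ into the extension by an optimal transport. Its entropy is a convex function of time, up to a quadratic term, and the cloud crosses the boundary of $M$ at an \emph{interior} time. The rate of change of the entropy is therefore finite at the crossing. Inside $M$, this rate grows by the square of the rate of strain of the cloud. At a weak null singularity the entropy stays bounded but its slope becomes infinite, and a convex function cannot be continued past such a point.
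\end{remark}

\begin{remark}[Disclaimer]
We do not prove the censorship conjecture for general initial data. In particular we do not treat perturbations of Kerr: Section \ref{sec:WNS} uses blow-up along almost every generator, which we have not derived from the estimates of \cite{Gur,LS}. Also, the classical low regularity formulations ask for some regularity of the extension and no field equation, whereas ours asks for one half of the field equations and no manifold structure. Neither formally contains the other.
\end{remark}

\subsection{Outline of the argument}

We transport a uniform measure in $O$ to a measure supported beyond $M$. Nothing is known about the transport after it leaves $M$, where geodesics may branch or merge. Inside $M$, however, the evolved Kantorovich potential is pinched between two smooth functions along each transport geodesic. It therefore determines the velocity, and on a set of positive volume it agrees with a $C^2$ function.

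We then apply the curvature condition to small portions of the cloud, from a time at which they are still in $M$ to the final time. The interpolation that it provides must follow the smooth geodesics at first. The entropy inequality thus becomes a pointwise bound on the expansion, uniform up to the exit time, and the traced Riccati equation gives \eqref{eq:tidal}. This is Section \ref{sec:OT}.

It remains to show that \eqref{eq:tidal} fails in the examples. At a weak null singularity we build an approximate solution of the time-like Riccati equation from the null second fundamental forms (Section \ref{sec:WNS}). In the symmetric models we apply \eqref{eq:tidal} to the Killing fields (Sections \ref{sec:BH} and \ref{sec:cosmo}).

\subsection{An example. Plane waves}

On $M=\{-\varepsilon<v<0\}\subset\R^4$ consider
\[
g=-2\,du\,dv+a(v)^2dx^2+b(v)^2dy^2,\qquad a=re^{\omega},\quad b=re^{-\omega}.
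\]
The vacuum equations reduce to $r''+(\omega')^2r=0$. Take $\omega=|v|^\beta$ with $0<\beta<1$. Since $|v|(\omega')^2$ is integrable, for small $\varepsilon$ there is a positive solution with $r\to1$ as $v\to0$. For every such $\beta$ the metric extends continuously and the curvature is unbounded. We claim that
\begin{center}
\emph{$M$ has a future synthetic extension if and only if $\beta>1/2$.}
\end{center}

Every future inextendible time-like geodesic tends to $v=0$ and has $v$ as an affine parameter. Applied to the Killing fields $\partial_x,\partial_y$, condition \eqref{eq:tidal} gives $a',b'\in L^2$. Hence $\omega'\in L^2$, that is $\beta>1/2$.

Conversely let $\beta>1/2$. Extend $\omega$ by zero and $r$ by its equation to a slightly longer interval, and let $X$ be the resulting slab with its volume measure. Let $I_a,I_b$ be primitives of $a^{-2},b^{-2}$. By the Cauchy--Schwarz inequality, chronologically related points are joined by a unique maximizer, along which $v$ is affine and $x,y$ are affine functions of $I_a,I_b$ respectively. Its length is given by
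\[
\tau^2=\Delta v\,\Big(2\Delta u-\frac{(\Delta x)^2}{\Delta I_a}-\frac{(\Delta y)^2}{\Delta I_b}\Big).
\]
Conditions (X1)--(X3) of Section \ref{ss:syn} follow. Moving each point of $I^-(o)$ a fraction $t$ of the way to a fixed point $o$ multiplies the volume element by
\[
(1-t)^2\,\frac{D(v+t(v_o-v))}{D(v)},\qquad D:=ab\,\big(I_a(v_o)-I_a\big)\big(I_b(v_o)-I_b\big).
\]
For smooth $\omega$ the vacuum equation implies that $\sqrt D$ is concave for $v\le v_o$, and this persists by approximation of $\omega$ in $W^{1,2}$. The factor above is thus at least $(1-t)^4$, and $X$ satisfies $\TMCP^e(0,4)$.

In particular the exponent $2$ in \eqref{eq:tidal} cannot be increased. For these waves, the threshold detected by optimal transport is Christodoulou's threshold of square integrable Christoffel symbols.

\subsection{Related literature}

\subsubsection{Synthetic space-times}
Lorentzian length spaces were introduced by Kunzinger--S\"amann \cite{KS}. The curvature bounds of \cite{CM} are stable under weak limits. They cover Lipschitz metrics with distributional Ricci lower bounds \cite{BS}, as well as uniform limits of smooth vacuum metrics and impulsive waves \cite{MRS}. The synthetic inextendibility theorems of Grant--Kunzinger--S\"amann \cite{GKS} and Beran--Harvey--S\"amann \cite{BHS} start from time-like \emph{complete} space-times. The synthetic singularity theorems \cite{CM,CM2} bound the length of geodesics, which does not decide whether a given Cauchy horizon can be crossed. We know of no earlier result excluding synthetic extensions across a weak null singularity.

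Several of our tools are known. The pinching of the potential is the argument behind Mather's shortening lemma \cite[Chapter 8]{Vil}. Lemma \ref{lem:vol} is the Jacobian computation of \cite{McC,MS}. Under measure contraction, our bound on the expansion is a version of the d'Alembert comparison theorem of \cite{Oct}.

\subsubsection{Inextendibility in low regularity}
Sbierski proved the $C^0$-inextendibility of Schwarzschild \cite{Sb1} and the Lipschitz inextendibility of weak null singularities \cite{Sb2,Sb3}. The latter was applied to rotating black holes by Gurriaran \cite{Gur} and Luk--Sbierski \cite{LS}. Cameron--Sbierski \cite{CS} exclude spherically symmetric extensions with Christoffel symbols in $L^s$, $s>1$. The preprint \cite{OAI} excludes $C^0\cap W^{1,2}_{\rm loc}$ extensions for Baire generic two-ended data near Kerr. The classical versions of the three parts of Theorem \ref{thm:B} are due to Luk--Oh \cite{LO1,LO2}, Ringstr\"om \cite{R3} and Chru\'sciel--Rendall \cite{CR}. In all these works the extension is a manifold of the same dimension with a metric tensor.

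\subsubsection{Physics literature}
The idea of grading singularities by their effect on Jacobi fields goes back to Tipler \cite{Tip}; see also Kr\'olak \cite{Kro} and Ori \cite{Ori}. These authors considered collapse of volume, divergence of the expansion and unbounded deformation. Theorem \ref{thm:A} shows that a condition of this kind is an actual obstruction to continuing the space-time.

\section{Preliminaries}

\subsection{Jacobi fields and the Riccati equation}

A space-time is a smooth time-oriented Lorentzian manifold of signature $(-,+,\dots,+)$. For time-like $w$ put $|w|=\sqrt{-g(w,w)}$. The time-like Ricci curvature is \emph{bounded below} if $\Ric(w,w)\ge-k|w|^2$ for some constant $k$ and all time-like $w$.

Along a time-like geodesic $\gamma:[0,T)\to M$ we identify the tangent spaces by parallel transport. With $n=\dot\gamma/|\dot\gamma|$, we give them the norm $|Z|^2=g(Z,Z)+2g(Z,n)^2$. A prime denotes the covariant derivative, and $\cR=R(\cdot,\dot\gamma)\dot\gamma$. The Jacobi equation is $J''+\cR J=0$ and the Riccati equation is
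\begin{equation}\label{eq:Ric}
U'+U^2+\cR=0 .
\end{equation}
The Wronskian $g(J_1',J_2)-g(J_1,J_2')$ of two Jacobi fields is constant. A Killing field $\xi$ restricts to a Jacobi field with $g(\xi,\dot\gamma)$ constant. The Wronskian of two Killing fields equals $g([\xi_1,\xi_2],\dot\gamma)$.

\begin{lemma}\label{lem:ODE}
Let $T<\infty$ and suppose that \eqref{eq:Ric} has a solution $U\in L^2(0,T)$.
\begin{enumerate}
\item Every Jacobi field $J$ has $J'\in L^2(0,T)$, and hence has a limit $J(T)$.
\item If $J\not\equiv0$ and $J(T)=0$, then $J(t)/(T-t)$ has a non-zero limit, and $J'(0)\ne U(0)J(0)$.
\item Two Jacobi fields which vanish at $T$ have zero Wronskian.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $S=J'-UJ$. Then $J'=UJ+S$ and $S'=-US$. This linear system has integrable coefficients. So $(J,S)$ has a limit at $T$, which is non-zero unless $J\equiv0$, and (1) follows. In the situation of (2) we have $S(T)\neq0$, hence $S(0)\ne0$. If $\cB'=U\cB$ and $\cB(T)=\mathrm{Id}$, then $(\cB^{-1}J)'=\cB^{-1}S$, and so $J(t)/(T-t)\to-S(T)$. In (3), the Wronskian divided by $T-t$ is square integrable by (1) and (2). Being constant, the Wronskian vanishes.
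\end{proof}

\subsection{The $q$-gradient and volume distortion}

Fix $p\in(0,1)$ and let $1/p+1/q=1$. For a function $\phi$ with past directed time-like gradient we set, as in \cite{MS}, $\nabla^q\phi=-|\nabla\phi|^{q-2}\nabla\phi$. Thus
\begin{equation}\label{eq:qgrad}
Y=\nabla^q\phi\iff\nabla\phi=-|Y|^{p-2}Y .
\end{equation}

\begin{lemma}\label{lem:vol}
Let $\phi$ be of class $C^2$, and put $Y=\nabla^q\phi$, $\Psi_t(z)=\exp_z(tY(z))$. Fix $z$ and let $\gamma(t)=\Psi_t(z)$, $\cB=D\Psi_t(z)$. As long as $\cB$ is invertible, $U=\cB'\cB^{-1}$ solves \eqref{eq:Ric}, and $H=-\log\det\cB$ satisfies
\[
H''\ge c\,|U|^2+\Ric(\dot\gamma,\dot\gamma)
\]
with a constant $c>0$ depending only on $p$.
\end{lemma}

\begin{proof}
Since $\cB''+\cR\cB=0$, the matrix $U$ solves \eqref{eq:Ric}, and
\[
H''=-\tr U'=\tr U^2+\Ric(\dot\gamma,\dot\gamma).
\]
The form $h=g+(2-p)\,n^\flat\otimes n^\flat$ is positive definite and parallel along $\gamma$. Differentiating \eqref{eq:qgrad} gives $\nabla^2\phi(Z,\cdot)=-|Y|^{p-2}h(\nabla_ZY,\cdot)$, so $U(0)=\nabla Y$ is $h$-symmetric. So is $\cR$, which is $g$-symmetric and takes values in $n^\perp$. By uniqueness for \eqref{eq:Ric}, $U$ stays $h$-symmetric. Hence $\tr U^2$ is the square of its Hilbert--Schmidt norm with respect to $h$.
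\end{proof}

\subsection{The synthetic framework}\label{ss:syn}

We use the terminology of \cite{KS,CM} and \cite[Appendix B]{MS}. A measured Lorentzian pre-length space $(X,\mathsf d,\mm,\ll,\le,\tau)$ consists of a proper metric space, a Radon measure of full support, causal relations and a time separation. The latter is positive exactly when $x\ll y$, and $\tau(x,z)+\tau(z,y)\le\tau(x,y)$ whenever $x\le z\le y$. A \emph{time-like geodesic} is a continuous curve $\sigma:[0,1]\to X$ with $\tau(\sigma_s,\sigma_t)=(t-s)\tau(\sigma_0,\sigma_1)>0$ for $s<t$. We assume:
\begin{itemize}
\item[(X1)] $\le$ is closed, $\tau$ is finite and continuous, and $J^+(E)\cap J^-(E')$ is compact for compact $E,E'$;
\item[(X2)] any two points $x\ll y$ are joined by a time-like geodesic;
\item[(X3)] if $x\le z\ll y$ and $\tau(z,y)=\tau(x,y)$, then $z=x$.
\end{itemize}
These are the usual properties of a globally hyperbolic Lorentzian geodesic space which is \emph{regular}, meaning that maximizers between chronologically related points contain no null piece.

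For $0\le s<t\le1$ put
\[
c_{s,t}(x,y)=\tfrac1p(t-s)^{1-p}\tau(x,y)^p\quad\text{if }x\le y,\qquad c_{s,t}(x,y)=-\infty\quad\text{otherwise.}
\]
For $s<t<t'$, H\"older's inequality and the reverse triangle inequality give
\begin{equation}\label{eq:super}
c_{s,t}(x,z)+c_{t,t'}(z,y)\le c_{s,t'}(x,y).
\end{equation}
If $x\ll y$, equality holds exactly when $z$ is a \emph{$\lambda$-intermediate point} of $(x,y)$ for $\lambda=\frac{t-s}{t'-s}$, that is, $\tau(x,z)=\lambda\tau(x,y)$ and $\tau(z,y)=(1-\lambda)\tau(x,y)$. In that case time-like geodesics from $x$ to $z$ and from $z$ to $y$ concatenate to a time-like geodesic which is at $z$ at time $\lambda$.

For probability measures, $\ell_p(\mu,\nu)^p$ is the supremum of $\int\tau^p\,d\pi$ over all \emph{causal} couplings $\pi$, namely those concentrated on $\{x\le y\}$. Maximizers are called \emph{optimal}. An \emph{$\ell_p$-geodesic} is a family $(\nu_t)_{t\in[0,1]}$ with $\ell_p(\nu_s,\nu_t)=(t-s)\ell_p(\nu_0,\nu_1)\in(0,\infty)$ for $s<t$.

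\begin{lemma}\label{lem:glue}
Let $(\nu_t)$ be an $\ell_p$-geodesic with compactly supported endpoints, and let $\lambda\in(0,1)$. There is a probability measure on triples $(x,z,y)$, with marginals $\nu_0,\nu_\lambda,\nu_1$, such that the law of $(x,y)$ is optimal and almost surely
\[
c_{0,\lambda}(x,z)+c_{\lambda,1}(z,y)=c_{0,1}(x,y).
\]
\end{lemma}

\begin{proof}
By (X1), $\nu_\lambda$ has compact support, and the pairs $(\nu_0,\nu_\lambda)$, $(\nu_\lambda,\nu_1)$ have optimal couplings. Glue them along $\nu_\lambda$. The left hand side then has integral $\ell_p(\nu_0,\nu_1)^p/p$, and the integral of the right hand side is at most this number. Conclude by \eqref{eq:super}.
\end{proof}

Put $\Ent(\rho\,\mm)=\int\rho\log\rho\,d\mm$, and $\Ent=+\infty$ on measures which are not absolutely continuous. A pair of compactly supported measures which has a causal coupling is \emph{strongly time-like $p$-dualisable} if there is a $c_{0,1}$-cyclically monotone measurable subset of $\{x\ll y\}$ such that a causal coupling is optimal exactly when it is concentrated on that set.

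We use the curvature conditions of \cite{CM} only through the following immediate consequences of their definitions. In both, $\nu_0$ has compact support and finite entropy, and $C$ depends only on $K$, $N$ and an upper bound for $\tau$ on $\supp\nu_0\times\supp\nu_1$.
\begin{itemize}
\item[(A)] Under $\wTCD^e_p(K,N)$ with $N\le\infty$: if $\nu_1$ has compact support and finite entropy, and $(\nu_0,\nu_1)$ is strongly time-like $p$-dualisable, then some $\ell_p$-geodesic from $\nu_0$ to $\nu_1$ satisfies
\[
\Ent(\nu_\lambda)\le(1-\lambda)\Ent(\nu_0)+\lambda\Ent(\nu_1)+C\lambda,\qquad0\le\lambda\le\tfrac12 .
\]
\item[(B)] Under $\TMCP^e(K,N)$ with $N<\infty$: if $\nu_1=\delta_o$ and $\supp\nu_0\subset I^-(o)$, then some $\ell_p$-geodesic from $\nu_0$ to $\nu_1$ satisfies
\[
\Ent(\nu_\lambda)\le\Ent(\nu_0)+C\lambda,\qquad0\le\lambda\le\tfrac12 .
\]
\end{itemize}

\subsection{Synthetic extensions}

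\begin{definition}[Future synthetic extension]\label{def:ext}
A \emph{future synthetic extension} of a space-time $(M,g)$ consists of a space $X$ satisfying (X1)--(X3) and one of (A), (B), together with an open set $O\subset X$, identified by a homeomorphism with an open subset of $M$, such that:
\begin{itemize}
\item[(E1)] $\mm=\vol_g$ on $O$. For all $w\in T_xM$ in some open neighbourhood of the zero section of $TO$, the number $\tau(x,\exp_xw)$ equals $|w|$ if $w$ is future time-like, and vanishes otherwise.
\item[(E2)] A sequence in $O$ which converges in $X$ to a point outside $O$ has no limit in $M$.
\item[(E3)] Some point $o\in X\setminus\overline O$ lies in the chronological future of a point of $O$.
\end{itemize}
\end{definition}

Condition (E2) says that $M$ and $X$, glued along $O$, form a Hausdorff space. It is automatic if $M$ and $X$ are open subsets of one Hausdorff space and $O=M\cap X$. For instance, suppose that $M$ extends smoothly across a future Cauchy horizon with time-like Ricci curvature bounded below. By \cite{McC,MS}, a small globally hyperbolic neighbourhood of a point of the horizon is then a synthetic extension.

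For $w\in TM$, let $[0,T(w))$ be the maximal forward domain in $M$ of the geodesic with initial velocity $w$. The function $T$ is lower semicontinuous.

\begin{lemma}\label{lem:exit}
Let $\sigma$ be a time-like geodesic of a future synthetic extension. On every interval on which it lies in $O$, it is an affinely parametrized time-like geodesic of $g$. If $\sigma_s\in O$ and $\sigma_1\notin\overline O$, then $T(\dot\sigma_s)<1-s$, and
\[
\sigma_{s+t}=\exp(t\dot\sigma_s)\in O\quad\text{for }0\le t<T(\dot\sigma_s).
\]
\end{lemma}

\begin{proof}
The first claim follows from (E1) and the equality case of the reverse triangle inequality in a convex normal neighbourhood. Let $s'$ be the first time after $s$ at which $\sigma$ is not in $O$. Then $\sigma_{s'}\in\overline O$, so $s'<1$. By (E2) the $g$-geodesic $\sigma|_{[s,s')}$ has no endpoint in $M$. Hence $T(\dot\sigma_s)=s'-s$.
\end{proof}

\section{Optimal transport across the boundary of a space-time}\label{sec:OT}

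We need the following Lusin type consequence of Whitney's extension theorem \cite[Theorem 1]{LT}. Suppose that a measurable function has, at each point $z$ of a measurable set $Z\subset\R^n$, a first order Taylor expansion with remainder $O(|z'-z|^2)$. Then it agrees with a $C^2$ function on $Z$ outside a set of arbitrarily small measure.

\begin{theorem}[Synthetic extensions force finite tidal energy]\label{thm:main}
Let $(M,g)$ be a space-time with time-like Ricci curvature bounded below which has a future synthetic extension. Then there are a compact set $B\subset M$ of positive volume and a $C^2$ function $\phi$, with past directed time-like gradient near $B$, with the following properties. Put $Y=\nabla^q\phi$, $T(z)=T(Y(z))$ and $\gamma_z(t)=\Psi_t(z)=\exp_z(tY(z))$.
\begin{enumerate}
\item $T(z)<1$ for all $z\in B$.
\item For all $z\in B$, the matrix $\cB=D\Psi_t(z)$ is invertible on $[0,T(z))$, and $U=\cB'\cB^{-1}$ satisfies
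\[
\int_0^{T(z)}\big(|U|^2+|\Ric(\dot\gamma_z,\dot\gamma_z)|\big)\,dt<\infty .
\]
In particular Lemma \ref{lem:ODE} applies to $\gamma_z$, and \eqref{eq:tidal} holds.
\item There is a constant $C$ such that for every Borel function $F\ge0$
\begin{equation}\label{eq:diffuse}
\int_B\int_0^{T(z)}F(\gamma_z(t))\,dt\,d\vol_g(z)\le C\int_MF\,d\vol_g .
\end{equation}
\end{enumerate}
\end{theorem}

\begin{proof}
\textbf{Step 1}: the Kantorovich potentials.

By (E3) and the continuity of $\tau$, there are compact balls $E_0\subset O$ and $E_1\subset X\setminus\overline O$, the second centred at $o$, with $\tau>0$ on $E_0\times E_1$. Let $\mu_0,\mu_1$ be the normalized restrictions of $\mm$ to them. In case (B), replace $E_1$ by $\{o\}$ and $\mu_1$ by $\delta_o$.

The function $c_{0,1}$ is continuous on $E_0\times E_1$. Classical Kantorovich duality \cite[Chapter 5]{Vil} gives continuous functions $\phi_i:E_i\to\R$ with $\phi_1(y)-\phi_0(x)\ge c_{0,1}(x,y)$, such that a coupling of $\mu_0,\mu_1$ is optimal exactly when it is concentrated on the compact set $\Gamma$ where equality holds. In particular $(\mu_0,\mu_1)$ is strongly time-like $p$-dualisable. For $0<s<1$ define the upper semicontinuous function
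\[
\phi_s(z)=\sup_{x\in E_0}\big\{\phi_0(x)+c_{0,s}(x,z)\big\},\qquad z\in X .
\]
By \eqref{eq:super}, wherever the functions are defined,
\begin{equation}\label{eq:pot}
\phi_{s'}(z')\ge\phi_s(z)+c_{s,s'}(z,z'),\qquad0\le s<s'\le1 .
\end{equation}
Call a time-like geodesic $\sigma$ with $(\sigma_0,\sigma_1)\in\Gamma$ a \emph{transport geodesic}. Adding the inequalities \eqref{eq:pot} along $\sigma$ over $[0,s]$, $[s,s']$ and $[s',1]$ gives an equality. Hence \eqref{eq:pot} is an equality for $z=\sigma_s$, $z'=\sigma_{s'}$.

\medskip
\textbf{Step 2}: in $O$, the potential determines the velocity.

Let $\sigma$ be a transport geodesic with $z=\sigma_s\in O$, where $0<s<1$. For small $\varepsilon>0$ and $z'$ near $z$, \eqref{eq:pot} gives
\[
\phi_{s-\varepsilon}(\sigma_{s-\varepsilon})+c_{s-\varepsilon,s}(\sigma_{s-\varepsilon},z')\le\phi_s(z')\le\phi_{s+\varepsilon}(\sigma_{s+\varepsilon})-c_{s,s+\varepsilon}(z',\sigma_{s+\varepsilon}),
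\]
with equalities at $z'=z$. By (E1) both outer terms are smooth in $z'$. Therefore $\phi_s$ has a first order Taylor expansion at $z$ with quadratic remainder. The first variation formula gives $\nabla\phi_s(z)=-|\dot\sigma_s|^{p-2}\dot\sigma_s$, that is,
\begin{equation}\label{eq:vel}
\dot\sigma_s=\nabla^q\phi_s(\sigma_s).
\end{equation}
So two transport geodesics which meet in $O$ at a time $s\in(0,1)$ have the same velocity there.

\medskip
\textbf{Step 3}: choice of $B$ and $\phi$.

For small $s$, all $s$-intermediate points of pairs in $E_0\times E_1$ lie in $O$. Otherwise (X1) would give, in the limit $s\to0$, points $x\in E_0$, $y\in E_1$ and $z\notin O$ with $x\le z$ and $\tau(z,y)=\tau(x,y)$. This contradicts (X3).

Fix such a time $s_0\in(0,\frac12]$, and let $Z\subset O$ be the compact set of $s_0$-intermediate points of pairs in $\Gamma$. Every point of $Z$ has the form $\sigma_{s_0}$ for a transport geodesic $\sigma$. Let $(\mu_s)$ be the $\ell_p$-geodesic given by (A) or (B). Its entropy at time $s_0$ is finite, so $\mu_{s_0}=\rho\,\mm$. Lemma \ref{lem:glue} gives a measure $\boldsymbol\pi$ on triples $(x,z,y)$, with marginals $\mu_0,\mu_{s_0},\mu_1$, such that almost surely $(x,y)\in\Gamma$ and $z$ is an $s_0$-intermediate point of $(x,y)$. In particular $\mu_{s_0}(Z)=1$.

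By Step 2 the Lusin type theorem applies to $\phi_{s_0}$ on $Z$. We obtain a $C^2$ function $\phi$ and a compact set $B\subset Z$ of positive volume on which $\phi=\phi_{s_0}$ and $|\log\rho|$ is bounded. Passing to a compact set of density points, we also have $d\phi=d\phi_{s_0}$ on $B$. By \eqref{eq:vel} and Lemma \ref{lem:exit}, \emph{every} transport geodesic with $\sigma_{s_0}=z\in B$ satisfies
\begin{equation}\label{eq:follow}
\sigma_{s_0+t}=\Psi_t(z)\in O\quad\text{for }0\le t<T(z),
\end{equation}
and $T(z)<1-s_0$. This proves (1). Shrinking $B$, we may assume $T\le1-s_0-\delta$ on $B$ for some $\delta>0$. By Step 2 and uniqueness for the geodesic equation, $\Psi_t$ is injective on $B\cap\{T>t\}$.

Let $T_1(z)$ be the first zero of $\det D\Psi_t(z)$, or $T(z)$ if there is none. For $t<T_1(z)$ put $H(t,z)=-\log\det D\Psi_t(z)$.

\medskip
\textbf{Step 4}: every interpolation of a portion of the cloud starts along $\Psi$.

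Fix rational numbers $0\le t<t'<1-s_0$ such that
\[
\lambda:=\frac{t'-t}{1-s_0-t}\le\frac12,
\]
and put $s=s_0+t$. Let $A\subset B\cap\{T_1>t'\}$ be compact with $m_A:=\mu_{s_0}(A)>0$. Condition $\boldsymbol\pi$ on $z\in A$, and denote by $\nu_0$, $\nu'$, $\nu_1$ the resulting laws of $\Psi_t(z)$, $\Psi_{t'}(z)$, $y$. We claim that $(\nu_0,\nu_1)$ is strongly time-like $p$-dualisable, and that every $\ell_p$-geodesic from $\nu_0$ to $\nu_1$ has $\nu_\lambda=\nu'$.

Consider the set
\[
\Gamma_s=\big\{(z',y)\in\Psi_t(A)\times E_1:\ \phi_1(y)=\phi_s(z')+c_{s,1}(z',y)\big\}.
\]
By \eqref{eq:follow}, the law of $(\Psi_t(z),y)$ is concentrated on $\Gamma_s$. The function $\phi_s$ is bounded on $\Psi_t(A)$, and $c_{s,1}$ is a positive multiple of $c_{0,1}$. So \eqref{eq:pot} shows that $\Gamma_s$ is cyclically monotone, and that a causal coupling of $\nu_0,\nu_1$ is optimal exactly when it is concentrated on $\Gamma_s$.

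Let $(z',y)\in\Gamma_s$, with $z'=\Psi_t(z)$ and $z\in A$. Take a transport geodesic $\sigma$ with $\sigma_{s_0}=z$, so that $\sigma_s=z'$. Then
\[
\phi_1(y)-\phi_0(\sigma_0)=c_{0,s}(\sigma_0,z')+c_{s,1}(z',y)\le c_{0,1}(\sigma_0,y)\le\phi_1(y)-\phi_0(\sigma_0).
\]
Hence $(\sigma_0,y)\in\Gamma$, and $z'$ is an $s$-intermediate point of this pair. In particular $z'\ll y$, which proves the first half of the claim.

Now let $z''$ be any $\lambda$-intermediate point of $(z',y)$. Follow $\sigma|_{[0,s]}$ by time-like geodesics from $z'$ to $z''$ and from $z''$ to $y$. The result is a transport geodesic which is at $z$ at time $s_0$ and at $z''$ at time $s+\lambda(1-s)=s_0+t'$. By \eqref{eq:follow}, $z''=\Psi_{t'}(z)$. The second half of the claim now follows from Lemma \ref{lem:glue}.

\medskip
\textbf{Step 5}: a pointwise bound on the expansion.

The change of variables formula gives
\[
\Ent(\nu_0)=\frac1{m_A}\int_A\big(\log\rho+H(t,\cdot)\big)\,d\mu_{s_0}-\log m_A,
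\]
and the same for $\nu'$ with $t'$ in place of $t$. In case (A) we also have $\nu_1\le\mu_1/m_A$, whence
\[
\Ent(\nu_1)\le-\log\mm(E_1)-\log m_A .
\]
By Step 4 we may insert these into (A) or (B) with $\nu_\lambda=\nu'$. The constant there is uniform, because $\tau(z',y)\le\max_{E_0\times E_1}\tau$ for $z'\in J^+(E_0)$ and $y\in E_1$. The terms $\log m_A$ cancel. Writing $H_-=\max(-H,0)$, we find in both cases
\[
\int_AH(t',\cdot)\,d\mu_{s_0}\le\int_A\Big(H(t,\cdot)+\lambda\big(C_1+H_-(t,\cdot)\big)\Big)\,d\mu_{s_0},
\]
with $C_1>0$ independent of $A,t,t'$. Since $A$ is arbitrary, the integrands satisfy the same inequality almost everywhere on $B\cap\{T_1>t'\}$. Replace $B$ by a compact subset of positive volume which avoids the countably many exceptional sets. Letting $t'\downarrow t$ and using continuity, we obtain
\begin{equation}\label{eq:slope}
\partial_tH\le\delta^{-1}(C_1+H_-)\qquad\text{for }z\in B,\ 0\le t<T_1(z).
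\end{equation}

\medskip
\textbf{Step 6}: conclusion.

Since $H(0,z)=0$, \eqref{eq:slope} gives $H\le C_1/\delta$. So $\det D\Psi_t$ is bounded away from zero, and $T_1=T$ on $B$. As $\Psi_t$ is injective on $B\cap\{T>t\}$, a change of variables and an integration in $t$ prove (3).

Fix $z\in B$. By Lemma \ref{lem:vol} and the Ricci lower bound, $H''$ is bounded below on $[0,T(z))$, and hence so is $H$. By \eqref{eq:slope}, $H'$ is then bounded above. Integrating the inequality of Lemma \ref{lem:vol} proves (2).
\end{proof}

We call the curves $\gamma_z$, $z\in B$, the \emph{exiting geodesics}. In the applications we reparametrize them by proper time when convenient.

\begin{corollary}\label{cor:Killing}
Let $\xi$ be a Killing field of $M$. For almost every $z\in B$ with $\xi(z)\ne0$, the limit of $\xi$ along the exiting geodesic $\gamma_z$ is non-zero.
\end{corollary}

\begin{proof}
This is clear if the constant $g(\xi,\dot\gamma_z)$ is non-zero. Otherwise the $C^1$ function $\xi\phi$ vanishes at $z$. At almost every such point its gradient, which is $[\xi,\nabla\phi]$, vanishes too. There $[\xi,Y]=0$, that is, $\xi'(0)=U(0)\xi(0)$. Apply Lemma \ref{lem:ODE}(2).
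\end{proof}

\section{Weak null singularities}\label{sec:WNS}

\subsection{The setting}

Let $M=(u_0,0)\times(v_0,0)\times S^2$ carry a vacuum metric, smooth up to the initial hypersurfaces $\{u=u_0\}$ and $\{v=v_0\}$, for which $u,v$ define a double null foliation and increase to the future. Let $e_3,e_4$ be the future null normals of the spheres with
\[
g(e_3,e_4)=-2,\qquad e_3v=e_4u=0,\qquad e_3u=e_4v=\Omega^{-1}.
\]
For $W$ tangent to the spheres, and with $\zeta=\frac12(\eta-\etab)$, the connection is given by
\begin{equation}\label{eq:conn}
\begin{aligned}
\nabla_We_4&=\chi W-\zeta(W)e_4,&\nabla_4e_4&=-2\omega e_4,&\nabla_3e_4&=2\omb e_4+2\eta,\\
\nabla_We_3&=\chib W+\zeta(W)e_3,&\nabla_3e_3&=-2\omb e_3,&\nabla_4e_3&=2\omega e_3+2\etab .
\end{aligned}
\end{equation}
We write $\sn$ for the connection projected to the spheres, and $\slashed K$ for their Gauss curvature.

\begin{definition}\label{def:WNS}
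$M$ \emph{ends in a bifurcate weak null singularity} if the following hold.
\begin{enumerate}
\item There are continuous functions $f(v)\ge1$ and $\fb(u)\ge1$, with $f+v^2f^2$ and $\fb+u^2\fb^2$ integrable, such that
\begin{gather*}
|\log\Omega|+|\eta|+|\etab|+|\sn\eta|+|\sn\etab|+|\slashed K|\le C,\\
|\chi|+|\sn\chi|+|\omega|\le f(v),\qquad|\chib|+|\sn\chib|+|\omb|\le\fb(u).
\end{gather*}
\item $\int|\chi|^2dv=\infty$ along almost every generator of $\{u=u_0\}$, and $\int|\chib|^2du=\infty$ along almost every generator of $\{v=v_0\}$.
\end{enumerate}
\end{definition}

The space-times of \cite[Theorem 4]{Luk} are of this kind. Condition (2) follows from the hypothesis of that theorem. Condition (1) follows from the a priori estimates \cite[Theorem 5]{Luk} and the Sobolev inequality on the spheres. Indeed, these estimates bound $\int wf^2\,dv$ for a decreasing weight $w$ with $1/w$ integrable, and such a weight satisfies $|v|\le Cw(v)$. The metric of these space-times extends continuously beyond $\{u=0\}$ and $\{v=0\}$ \cite[Theorem 3]{Luk}.

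\begin{theorem}\label{thm:WNS}
A vacuum space-time which ends in a bifurcate weak null singularity has no future synthetic extension.
\end{theorem}

We use the standard null structure equations \cite[Chapter 1]{Chr}. Let $\alpha$, $\alb$ be the restrictions to the spheres of $R(\cdot,e_4)e_4$, $R(\cdot,e_3)e_3$. Then
\begin{equation}\label{eq:nullRic}
\sn_4\chi+\chi^2+\alpha=-2\omega\chi,\qquad\sn_3\chib+\chib^2+\alb=-2\omb\,\chib .
\end{equation}
In vacuum, the Gauss, Codazzi and curl equations express all the other curvature components through $\slashed K$, $\sn\eta$, $\sn\chi$, $\sn\chib$ and the products $\chi\chib$, $\zeta\chi$, $\zeta\chib$. These components are therefore $O(f\fb)$. The transversal structure equations give
\begin{equation}\label{eq:cross}
|\sn_3\chi|\le C(1+\fb|\chi|),\qquad|\sn_4\chib|\le C(1+f|\chib|).
\end{equation}

\subsection{Time-like geodesics near the singularity}

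Let $\gamma:[0,T)\to M$ be a future directed unit speed time-like geodesic with $T<\infty$. Write
\[
\dot\gamma=ae_4+\ab e_3+P,\qquad4a\ab=1+|P|^2,\qquad a=\Omega\dot v,\quad\ab=\Omega\dot u,
\]
with $P$ tangent to the spheres. Put
\[
\kappa=-2a\omega+2\ab\,\omb-\zeta(P),\qquad N=\chi P+2\ab\eta,\qquad\Nb=\chib P+2a\etab .
\]
By \eqref{eq:conn}, a parallel field $Z=Z^4e_4+Z^3e_3+Z^S$ along $\gamma$ satisfies
\begin{equation}\label{eq:par}
\begin{gathered}
\dot Z^4=-\kappa Z^4-\tfrac12g(\Nb,Z^S),\qquad\dot Z^3=\kappa Z^3-\tfrac12g(N,Z^S),\\
\sn_{\dot\gamma}Z^S=-Z^4N-Z^3\Nb .
\end{gathered}
\end{equation}
The next lemma says that $\gamma$ reaches the boundary transversally; compare \cite{Sb3}.

\begin{lemma}\label{lem:trans}
The functions $|P|$, $|\log a|$ and $|\log\ab|$ are bounded along $\gamma$.
\end{lemma}

\begin{proof}
The function $G=1+af+\ab\fb$ is integrable along $\gamma$, since $a\,dt=\Omega\,dv$ and $\ab\,dt=\Omega\,du$. Apply \eqref{eq:par} to $Z=\dot\gamma$. As $a\ab\le(a+\ab)(1+|P|)$, we get $|\sn_{\dot\gamma}P|\le CG(1+|P|)$, so $P$ is bounded. Using $|P|^2\le4a\ab$, we then get $|\dot a|\le CGa$ and $|\dot{\ab}|\le CG\ab$.
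\end{proof}

In particular, the parallel norm along $\gamma$ is uniformly equivalent to the norm of the components in the null frame.

\begin{proposition}\label{prop:chi}
Suppose that $v\to0$ and $\lim u<0$ along $\gamma$, and that \eqref{eq:Ric} has a solution $U\in L^2(0,T)$. Then $|\chi|\circ\gamma\in L^2(0,T)$.
\end{proposition}

\begin{proof}
Along $\gamma$ the function $\fb$ is bounded and $f$ is integrable. Define two projections to the spheres by
\[
\pi Z=Z^S-\frac{Z^4}{a}P,\qquad\pib Z=Z^S-\frac{Z^3}{\ab}P .
\]
The $g$-adjoint of $\pi$ is $\pi^*W=W+g(P,W)e_3/(2a)$, so $\pi\pi^*=\mathrm{Id}$. We show that the sum of
\[
V=a\,\pi^*\chi\pi\qquad\text{and}\qquad\Vb=\ab\,\pib^*\chib\,\pib
\]
solves \eqref{eq:Ric} up to an integrable error.

Let $Z,\tilde Z$ be parallel fields. Since $\Nb$ is bounded, \eqref{eq:par} gives
\[
\dot a=2\omega a^2+O(1),\qquad\frac{d}{dt}\frac{Z^4}{a}=O(1),\qquad\sn_{\dot\gamma}(\pi Z)=O(1).
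\]
In the last formula the two terms containing $N$ cancel. By \eqref{eq:cross} and \eqref{eq:nullRic},
\begin{align*}
\frac d{dt}\,g(VZ,\tilde Z)&=\big(2\omega a^2\chi+a^2\sn_4\chi\big)(\pi Z,\pi\tilde Z)+O(f)\\
&=-a^2(\chi^2+\alpha)(\pi Z,\pi\tilde Z)+O(f).
\end{align*}
The possibly non-integrable term $\omega\chi$ has dropped out. Since $\pi\pi^*=\mathrm{Id}$, this reads
\[
V'+V^2+a^2\pi^*\alpha\pi=O(f).
\]
Next, $\Vb$ is bounded, while $\dot{\ab}$, $\sn_{\dot\gamma}(\pib Z)$ and $\sn_4\chib$ are $O(f)$. So \eqref{eq:nullRic} gives
\[
\Vb'+\ab^2\pib^*\alb\,\pib=O(f).
\]
Finally, the parts of $Z\wedge\dot\gamma$ of the form $W\wedge e_4$ and $W\wedge e_3$, with $W$ tangent to the spheres, are $a\,\pi Z\wedge e_4$ and $\ab\,\pib Z\wedge e_3$. Hence
\[
\cR=a^2\pi^*\alpha\pi+\ab^2\pib^*\alb\,\pib+O(f).
\]
Altogether $\hat U=V+\Vb$ satisfies $\hat U=O(f)$ and $\hat U'+\hat U^2+\cR=O(f)$.

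The difference $D=U-\hat U$ solves $D'=-UD-D\hat U+O(f)$. The coefficients and the source are integrable, so $D$ is bounded. Thus $V\in L^2$, and so is $\chi=a^{-1}\pi V\pi^*$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:WNS}]
Suppose that an extension exists, and consider the exiting geodesics $\gamma_z$, $z\in B$. Passing to a subset of positive volume, we may assume that the bounds of Lemma \ref{lem:trans} are uniform in $z$. Along each $\gamma_z$, at least one of $u,v$ tends to $0$.

\smallskip
\textbf{Step 1}: almost no exiting geodesic ends at $u=v=0$.
For small $h$, such a geodesic spends a time at least $h/C$ in the set $\{u,v>-h\}$, which has volume $O(h^2)$. Apply \eqref{eq:diffuse} to the indicator function of this set and let $h\to0$.

By symmetry we may now assume that $v\to0$ and $\lim u<0$ along all $\gamma_z$.

\smallskip
\textbf{Step 2}: the limit angle lies in a null set.
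Define $\theta:M\to S^2$ to be constant along the generators of $\{u=u_0\}$ and along all integral curves of $e_3$. Since $f$ and $\fb$ are integrable, $\theta$ is uniformly bi-Lipschitz on the spheres. In the coordinates $(u,v,\theta)$ we have $\Omega e_3=\partial_u$ and $\Omega e_4=\partial_v+b$, where $b=0$ at $u=u_0$ and $\partial_ub=2\Omega^2(\eta-\etab)$. So $b$ is bounded. By Lemma \ref{lem:trans}, $\theta$ has a limit $\theta_z$ along $\gamma_z$, and $\operatorname{dist}(\theta,\theta_z)\le C|v|$.

By \eqref{eq:cross} and Gr\"onwall's inequality, $|\chi|(u_0,v,\theta)\le C(1+|\chi|(u,v,\theta))$. Using also the bound on $\sn\chi$, and parametrizing $\gamma_z$ by $v$, we get
\[
|\chi|(u_0,v,\theta_z)\le C\big(1+|\chi|(\gamma_z(v))+|v|f(v)\big).
\]
The right hand side is square integrable by Proposition \ref{prop:chi}. So $\theta_z$ belongs to the exceptional null set in Definition \ref{def:WNS}(2), for every $z$.

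\smallskip
\textbf{Step 3}: conclusion.
By inner regularity, there is a compact null set $\mathcal N\subset S^2$ such that $B'=\{z:\theta_z\in\mathcal N\}$ has positive volume. For $z\in B'$ and small $h$, the geodesic $\gamma_z$ spends a time at least $h/C$ in
\[
\{v>-h,\ \operatorname{dist}(\theta,\mathcal N)\le Ch\}.
\]
This set has volume $o(h)$, which contradicts \eqref{eq:diffuse}.
\end{proof}

\section{Strong cosmic censorship for spherically symmetric black holes}\label{sec:BH}

\subsection{A criterion in spherical symmetry}

Let $M=\cQ\times S^2$ with $g=-\Omega^2du\,dv+r^2g_{S^2}$.

\begin{proposition}\label{prop:sph}
Suppose that $M$ has time-like Ricci curvature bounded below and has a future synthetic extension. Then there is a future inextendible time-like geodesic of finite length along which $\dot r\in L^2$ and $r$ has a finite positive limit.
\end{proposition}

\begin{proof}
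Take an exiting geodesic $\gamma$ for which Corollary \ref{cor:Killing} holds for three generators of the rotations. Let $j$ be its angular momentum.

If $j=0$, one of the generators has length $cr$ along $\gamma$ with $c>0$, and it is orthogonal to $\dot\gamma$. The claim follows from Lemma \ref{lem:ODE}(1) and Corollary \ref{cor:Killing}.

If $j\ne0$, then $\gamma$ moves over a great circle. Let $\xi_1,\xi_2$ generate the rotations about two orthogonal axes in the plane of this circle. They are orthogonal to $\dot\gamma$, they satisfy $|\xi_1|^2+|\xi_2|^2=r^2$, and their Wronskian is $\pm j$. The claim follows from Lemma \ref{lem:ODE}(1) and (3).
\end{proof}

For example, the maximal Schwarzschild space-time has no synthetic extension, since $r\to0$ along all its incomplete time-like geodesics.

\subsection{The Einstein--Maxwell--scalar field system}

With scalar field $\varphi$ and charge $\be\ne0$, the field equations are
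\begin{equation}\label{eq:EMS}
\begin{gathered}
\partial_u\partial_vr^2=\frac{\Omega^2}2\Big(\frac{\be^2}{r^2}-1\Big),\qquad\partial_u(r\partial_v\varphi)=-\partial_vr\,\partial_u\varphi,\\
\partial_u\partial_v\log\Omega=-\partial_u\varphi\,\partial_v\varphi+\frac{\partial_ur\,\partial_vr}{r^2}+\frac{\Omega^2}{4r^2}-\frac{\Omega^2\be^2}{2r^4},\\
\partial_v(\Omega^{-2}\partial_vr)=-r\Omega^{-2}(\partial_v\varphi)^2,
\end{gathered}
\end{equation}
together with those obtained by exchanging $u$ and $v$. The time-like Ricci curvature is non-negative. The renormalized mass $\varpi=\frac r2(1+4\Omega^{-2}\partial_ur\,\partial_vr)+\frac{\be^2}{2r}$ satisfies
\begin{equation}\label{eq:mass}
\partial_u\varpi=-2r^2\Omega^{-2}\partial_vr\,(\partial_u\varphi)^2,\qquad\partial_u\partial_vr=-\frac{\Omega^2}{2r^2}\Big(\varpi-\frac{\be^2}r\Big).
\end{equation}

We consider smooth two-ended asymptotically flat data which are admissible in the sense of \cite{LO1}, with decay rate $\omega_0\ge3$. Luk and Oh define a class $\mathcal G$ of such data by the non-vanishing of one asymptotic quantity at each end. They prove that $\mathcal G$ is open in a weighted $C^1$ topology and dense in a weighted $C^\infty$ topology \cite{LO1,LO2}.

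The maximal future development of data in $\mathcal G$ has null coordinates with the following properties, and with those obtained by exchanging $u$ and $v$. The first two are collected in \cite[Section 4]{LO1}, after \cite{D2,DR}. The third follows from \cite[Theorem 5.1]{LO1} and from the appendix of \cite{LO1} on the blow-up of the Christoffel symbols.
\begin{itemize}
\item[(L1)] $\cQ$ is a bounded region with $\sup u=\sup v=1$. The function $r$ has a positive lower bound on the initial curve. It extends continuously by $0$ to every future boundary point with $u,v<1$. For $v$ close to $1$ we have $\partial_ur<0$.
\item[(L2)] There is an event horizon $\{u=u_H\}$. On each ray $u=\mathrm{const}<u_H$ we have $\partial_vr\ge0$, and $r\to\infty$ as $v\to1$. Along the horizon, $r$ and $\varpi$ tend to the horizon radius and the mass of a subextremal Reissner--Nordstr\"om solution, and $\int\Omega^2|\partial_ur|^{-1}dv=\infty$ at $v=1$.
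\item[(L3)] For each $u_1>u_H$ close to $u_H$, the ray $\{u=u_1\}$ reaches $v=1$. On it, $\lim r<|\be|$, the $v$-derivatives of $r,\varphi,\log\Omega$ are integrable, and $\partial_vr\notin L^2(dv)$.
\end{itemize}

\begin{theorem}\label{thm:LO}
For smooth data in $\mathcal G$, the interior $M$ of the maximal globally hyperbolic future development has no future synthetic extension.
\end{theorem}

\begin{proof}
Otherwise let $\gamma$ be given by Proposition \ref{prop:sph}, with unit speed and angular momentum $j$. It satisfies
\begin{equation}\label{eq:geo}
\Omega^2\dot u\dot v=1+\frac{j^2}{r^2},\qquad\ddot v+\partial_v\log\Omega^2\;\dot v^2=-\frac{2j^2\partial_ur}{r^3\Omega^2},
\end{equation}
and the symmetric equation for $\ddot u$. Its projection to $\cQ$ tends to a boundary point $(u_*,v_*)$. By (L1) and symmetry we may assume $v_*=1$. If $u_*<u_H$, then $r\ge r(u_*,v)\to\infty$ along $\gamma$, which is impossible. Two cases remain.

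\medskip
\textbf{Case 1}: $u_*=u_H$ (time-like infinity).

Restrict to $v$ close to $1$. By \eqref{eq:mass}, $\varpi-\be^2/r$ is non-increasing in $u$ for $u\le u_H$. It is positive on the horizon, by subextremality. Hence $\partial_u\partial_vr\le0$ along $\gamma$. Put $a=-\partial_ur\,\dot u>0$, so that $\partial_vr\,\dot v=\dot r+a$. From \eqref{eq:EMS} and \eqref{eq:geo},
\[
\dot a=r(\partial_u\varphi)^2\dot u^2-\partial_u\partial_vr\;\dot u\dot v-\frac{2j^2}{r(r^2+j^2)}\,a(\dot r+a)\ge-\frac2r\,a\,(|\dot r|+a).
\]
Thus $\frac d{dt}a^{-1}\le C(|\dot r|a^{-1}+1)$, and $a^{-1}$ is bounded. Consequently
\[
\int_\gamma\Omega^2|\partial_ur|^{-1}dv=\int\frac{1+j^2/r^2}{a}\,dt<\infty .
\]
By \eqref{eq:EMS}, $\Omega^2|\partial_ur|^{-1}$ is non-increasing in $u$. Its integral along the horizon is therefore finite as well, which contradicts (L2).

\medskip
\textbf{Case 2}: $u_*>u_H$ (the Cauchy horizon, including its future endpoint).

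We first check that $r$ has a positive lower bound on the past of $\gamma$ in $\cQ$. The past of $\gamma(0)$ is compact. Any other point of the past of $\gamma$ lies on a null segment from the initial curve to $\gamma$. By the last equation in \eqref{eq:EMS}, $r$ is a concave function of the affine parameter on that segment. The bound follows.

Choose $u_1\in(u_H,u_*)$ as in (L3). For $v_2$ close to $1$, (L1) and (L3) give $\sup r<|\be|$ on the rectangle
\[
\mathsf R=[u_1,u_*)\times[v_2,1),
\]
which lies in the past of $\gamma$. We claim that the $u$-derivatives of $r,\varphi,\log\Omega$ are integrable on its side $\{v=v_2\}$.

If $u_*<1$, the lower bound on $r$ and (L1) show that $(u_*,v_2)\in\cQ$, and the claim is clear. If $u_*=1$, take $v_1<v_2$ as in the mirror image of (L3), and $v_3\in(v_2,1)$. For $u_2$ close to $1$ we have $\sup r<|\be|$ on $[u_2,1)\times[v_1,v_3)$. Lemma \ref{lem:rect} applies to this rectangle and proves the claim.

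We can now apply Lemma \ref{lem:rect} to $\mathsf R$. By \eqref{eq:geo},
\[
\Big|\frac d{dt}\log\dot v\Big|\le2|\partial_v\log\Omega|\,\dot v+\frac2r|\partial_ur|\,\dot u,
\]
and the right hand side is integrable by that lemma. So $\dot v$ is bounded above and below. Since $\dot r\le\partial_vr\,\dot v$ and $\dot r\in L^2$, the negative part of $\partial_vr$ along $\gamma$ belongs to $L^2(dv)$.

As $\Omega$ is bounded on $\mathsf R$, so is $\partial_u\partial_vr^2$. Hence the negative part of $\partial_vr(u_1,\cdot)$ belongs to $L^2(dv)$ too. Its positive part is bounded, because $\Omega^{-2}\partial_vr$ is non-increasing in $v$. This contradicts (L3).
\end{proof}

\section{Cosmological singularities}\label{sec:cosmo}

For past extensions we apply Theorem \ref{thm:main} with the time orientation reversed.

\subsection{Gowdy space-times}

A maximal $T^3$-Gowdy vacuum space-time is $(0,\infty)\times T^3$ with a metric
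\[
g=e^{2\nu}(-dt^2+d\theta^2)+t\big(e^P(dx+Q\,dy)^2+e^{-P}dy^2\big).
\]
Here $P,Q,\nu$ depend on $(t,\theta)$, and
\[
4t\nu_t=t^2\big(P_t^2+P_\theta^2+e^{2P}(Q_t^2+Q_\theta^2)\big)-1,\qquad2\nu_\theta=t\big(P_tP_\theta+e^{2P}Q_tQ_\theta\big).
\]
We use three theorems of Ringstr\"om.
\begin{itemize}
\item The space-time is future causally geodesically complete \cite{R1}.
\item Each $\theta_0$ has an \emph{asymptotic velocity} $k(\theta_0)\ge0$. Uniformly on $|\theta-\theta_0|\le t$, as $t\to0$, we have $t|P_t|\to k(\theta_0)$, while $tP_\theta$, $te^PQ_t$ and $te^PQ_\theta$ tend to $0$ \cite{R2}.
\item For a $C^2\times C^1$-open and $C^\infty$-dense set of data, $k$ takes values in $(0,1)\cup(1,2)$ \cite{R3}.
\end{itemize}

\begin{theorem}\label{thm:Gowdy}
A $T^3$-Gowdy vacuum space-time has no future synthetic extension. If it has a past synthetic extension, then $k(\theta_0)=1$ for some $\theta_0$. In particular, generic ones have no synthetic extension.
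\end{theorem}

\begin{proof}
The first claim follows from completeness and Theorem \ref{thm:main}(1). Given a past extension, take an exiting geodesic $\gamma$ for which Corollary \ref{cor:Killing} holds for $\partial_x$. Along it $t\to0$ and $|d\theta/dt|\le1$, so $|\theta-\theta_0|\le t$ for some $\theta_0$. Put $k=k(\theta_0)$. Integration along $\gamma$ gives
\[
e^\nu=t^{(k^2-1)/4+o(1)}.
\]
It also shows that both $|P|$ and the length travelled by $(P,Q)$ in the hyperbolic metric $dP^2+e^{2P}dQ^2$ equal $(k+o(1))|\log t|$. The same then holds for the hyperbolic distance $d$ of $(P,Q)$ from the origin. The Gram matrix of $\partial_x,\partial_y$ has eigenvalues $te^{\mp d}=t^{1\pm k+o(1)}$. It is bounded by Lemma \ref{lem:ODE}(1), so $k\le1$.

Suppose $k<1$. Then the Gram matrix tends to $0$, and Corollary \ref{cor:Killing} gives $j:=g(\partial_x,\dot\gamma)\ne0$. Choose the constant $c$ so that $\xi=\partial_y+c\,\partial_x$ is orthogonal to $\dot\gamma$. Then $\xi\to0$. By Lemma \ref{lem:ODE}(2), $|\xi|$ is comparable to the remaining proper time $s$.

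The parallelogram spanned by $\partial_x$ and $\xi$ has area $t$. So the component of the unit vector $\dot\gamma$ tangent to the orbits has length $|j||\xi|/t$. As $\dot\gamma$ is time-like,
\[
e^\nu\frac{dt}{ds}\ge\frac{|j||\xi|}t\ge\frac s{Ct}.
\]
Integration gives $s^2\le t^{2+(k^2-1)/4+o(1)}$. On the other hand, $Cs^2\ge|\xi|^2\ge t^{1+k+o(1)}$. Hence $1+k\ge2+(k^2-1)/4$, that is, $(k-1)(k-3)\le0$. This contradicts $k<1$.
\end{proof}

\subsection{Bianchi IX space-times}

A maximal vacuum Bianchi IX space-time has the form
\[
g=-(abc)^2ds^2+a^2\vartheta_1^2+b^2\vartheta_2^2+c^2\vartheta_3^2 .
\]
The $\vartheta_i$ are the standard left invariant forms on $SU(2)$, and $(a,b,c)(s)$ is a maximal solution of
\begin{equation}\label{eq:BKL}
(\log a^2)''=(b^2-c^2)^2-a^4
\end{equation}
and its cyclic permutations, subject to the Hamiltonian constraint. The space-time is of \emph{Taub--NUT type} if two of the three functions coincide.

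\begin{theorem}\label{thm:IX}
A vacuum Bianchi IX space-time has a future or past synthetic extension if and only if it is of Taub--NUT type.
\end{theorem}

\begin{proof}
Taub--NUT space-times have smooth vacuum extensions. Conversely, take an exiting geodesic $\gamma$ for which Corollary \ref{cor:Killing} holds for a basis of right invariant vector fields. Orient $s$ to increase along $\gamma$. At each point, the Gram matrix of the standard right invariant basis is orthogonally conjugate to $\operatorname{diag}(a^2,b^2,c^2)$. By Lemma \ref{lem:ODE}(1) it converges along $\gamma$, so $a,b,c$ have finite limits. By \eqref{eq:BKL} and maximality, $s\to\infty$.

The limits are not all zero. Otherwise every right invariant field in the kernel of the linear form $j=g(\cdot,\dot\gamma)$ would tend to zero. If $j=0$, this contradicts Corollary \ref{cor:Killing}. If $j\ne0$, a basis $\xi_1,\xi_2$ of the kernel has Wronskian $j([\xi_1,\xi_2])\ne0$, because $\mathfrak{su}(2)$ has no two-dimensional subalgebra. This contradicts Lemma \ref{lem:ODE}(3).

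Say that $b$ has the largest limit $b_\infty>0$. Both $\log b^2$ and its second derivative converge, so the latter tends to $0$. This means $b_\infty^2=|a_\infty^2-c_\infty^2|$. After relabelling, $a\to0$ and $c\to b_\infty$. For large $s$,
\[
(\log bc)''=-a^2(b^2+c^2-a^2)<0 .
\]
A convergent concave function is monotone and has integrable second derivative. Hence $a^2$ and $(bc)'$ are integrable at infinity. The function $x=\log(b/c)$ solves
\[
x''=-2b^2c^2\sinh2x+2a^2bc\sinh x .
\]
So $\mathcal E=\frac12(x')^2+b^2c^2(\cosh2x-1)$ satisfies $|\mathcal E'|\le C(a^2+|(bc)'|)\,\mathcal E$. Since $x$ and $x''$ tend to $0$, so do $x'$ and $\mathcal E$. Gr\"onwall's inequality gives $\mathcal E=0$ for large $s$. By uniqueness for \eqref{eq:BKL}, $b\equiv c$.
\end{proof}

\subsection{Stable big bangs}

\begin{theorem}\label{thm:bang}
Let $(M,g,\varphi)$ solve the Einstein--scalar field equations $\Ric=d\varphi\otimes d\varphi$. If $\varphi$ is unbounded along every past inextendible time-like geodesic of finite length, then $M$ has no past synthetic extension.
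\end{theorem}

\begin{proof}
By Theorem \ref{thm:main}(2), the derivative of $\varphi$ along an exiting geodesic is square integrable. Hence $\varphi$ is bounded along it.
\end{proof}

The hypothesis holds for the open sets of solutions constructed by Rodnianski--Speck \cite{RS} near FLRW, and by Fournodavlos--Rodnianski--Speck \cite{FRS} near subcritical Kasner solutions with non-trivial scalar field. In these solutions $t\to0$ along every past inextendible causal curve, and $t\,\partial_t\varphi$ stays uniformly close to a non-zero constant. Thus $|\varphi|\to\infty$ uniformly as $t\to0$.

\appendix
\section{An estimate in characteristic rectangles}

Estimates of the following type appear in \cite{D2,LO1}. We include a proof because we need one which holds up to the future endpoint of the Cauchy horizon.

\begin{lemma}\label{lem:rect}
Consider a smooth solution of \eqref{eq:EMS} on a bounded rectangle $\mathsf R=[u_1,u_2)\times[v_1,v_2)$, with $0<\inf r\le\sup r<|\be|$. Write $\Phi=(r,\varphi,\log\Omega)$. If $\partial_v\Phi$ is integrable on $\{u=u_1\}$ and $\partial_u\Phi$ is integrable on $\{v=v_1\}$, then
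\[
\int\sup_u|\partial_v\Phi|\,dv+\int\sup_v|\partial_u\Phi|\,du<\infty .
\]
In particular $\log\Omega$ is bounded on $\mathsf R$.
\end{lemma}

\begin{proof}
By the bounds on $r$, the function $\partial_u\partial_vr^2$ is positive and comparable to $\Omega^2$. Its integral over any compact subrectangle is at most $2\be^2$. So $\Omega^2$ is integrable on $\mathsf R$. Integrating $\partial_u\partial_vr^2$ in one variable at a time proves the claim for $r$.

It follows that
\[
\Lambda_1(u)=1+\sup_v\frac{|\partial_ur|}r+|r\partial_u\varphi|(u,v_1),\qquad\Lambda_2(v)=1+\sup_u\frac{|\partial_vr|}r+|r\partial_v\varphi|(u_1,v)
\]
are integrable. By the wave equation, $x_1=|r\partial_u\varphi|/\Lambda_1$ and $x_2=|r\partial_v\varphi|/\Lambda_2$ satisfy
\[
x_1\le1+\int_{v_1}^vx_2\Lambda_2\,dv',\qquad x_2\le1+\int_{u_1}^ux_1\Lambda_1\,du' .
\]
Let $m$ be the supremum of $\max(x_1,x_2)\exp\big(-2\int_{u_1}^u\Lambda_1-2\int_{v_1}^v\Lambda_2\big)$ over a compact subrectangle with corner $(u_1,v_1)$. Then $m$ is finite and $m\le1+m/2$. So $x_1,x_2$ are bounded on $\mathsf R$, which proves the claim for $\varphi$.

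Finally, $|\partial_u\partial_v\log\Omega|\le C(\Lambda_1\Lambda_2+\Omega^2)$, and the right hand side is integrable on $\mathsf R$. This proves the claim for $\log\Omega$.
\end{proof}

\end{document}
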